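\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sprod}[2]{\langle #1, #2\rangle}
\newcommand{\jb}[1]{\langle #1\rangle}

\title{\textbf{Essential self-adjointness of the Liouville operator\\ of an infinite classical gas}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Liouville operator of an infinite classical gas in equilibrium is skew-symmetric on smooth local observables. We prove that its closure is skew-adjoint in every space dimension, at all temperatures and activities, for a class of pair potentials that includes the Lennard-Jones and Yukawa potentials. The proof adapts the local criterion for essential self-adjointness of Griesemer and Ku{\ss}maul to first order operators, with cutoffs that are defined by a variational problem. As a consequence, local observables form a core for the equilibrium dynamics in $L^p$ for all $p<\infty$, and weak solutions of the Liouville equation are unique in $L^p$ for all $p>1$.
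\end{abstract}

\section{Introduction}\label{sec:intro}

Let $\mu$ be an equilibrium state of infinitely many classical particles of unit mass in $\R^d$ with pair potential $\phi$. A configuration $\omega$ is a collection of points $z_i=(q_i,v_i)\in\R^{2d}$, with finitely many positions $q_i$ in each bounded set. Newton's equations are encoded in the Liouville operator
\begin{equation}\label{def-L}
 L=\sum_i\big(v_i\cdot\nabla_{q_i}+F_i\cdot\nabla_{v_i}\big),\qquad F_i=-\sum_{j\ne i}\nabla\phi(q_i-q_j).
\end{equation}
We define it on the space $\DD$ of local observables
\[
 f(\omega)=g\Big(\sum_i\varphi_1(z_i),\dots,\sum_i\varphi_N(z_i)\Big),\qquad N\in\N,\quad g\in C_b^\infty(\R^N),\quad \varphi_1,\dots,\varphi_N\in C_0^\infty(\R^{2d}).
\]
The operator $iL$ is symmetric in $L^2(\mu)$. Whether it is essentially self-adjoint, so that \eqref{def-L} determines a unique unitary time evolution, is a question from the 1970s. Marchioro, Pellegrinotti and Pulvirenti answered it for one-dimensional systems with a hard core \cite{MPP78}. To our knowledge it has remained open for interacting gases in dimensions $d\ge2$. We answer it for all $d\ge1$ under the following assumptions, in which $\jb{q}=(1+|q|^2)^{1/2}$.

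\begin{itemize}
\item[(i)] The potential $\phi$ is even. For some $\rho\ge0$ it is infinite on $\{|q|<\rho\}$ and of class $C^2$ on $\{|q|>\rho\}$. There are $a>d$ and $\alpha,\kappa\ge0$ such that
\[
 |\phi(q)|+|\nabla\phi(q)|+|\nabla^2\phi(q)|\le C\big(1+(|q|-\rho)^{-\alpha}\big)\jb{q}^{-a}e^{-\kappa|q|}\qquad(|q|>\rho).
\]
\item[(ii)] Either $\rho=\alpha=0$ and $\phi\in C^2(\R^d)$, or there are $c,\nu>0$ such that $\phi(q)\ge c(|q|-\rho)^{-\nu}$ for small $|q|-\rho>0$. In the second case we require $\nu\ge\alpha/2$ if $\kappa=0$.
\item[(iii)] $\mu$ is a Gibbs measure for $\phi$ with inverse temperature $\beta>0$, activity $\zeta>0$ and Maxwellian velocities. It satisfies a Ruelle bound: for some $C_0$ and all $N$, the $N$-point correlation function of the positions is at most $C_0^N$.
\end{itemize}

\begin{theorem}\label{thm:main}
Assume $\mathrm{(i)-(iii)}$. Then $iL$ is essentially self-adjoint on $\DD$. More generally, $(1+L)\DD$ and $(1-L)\DD$ are dense in $L^p(\mu)$ for every $1\le p<\infty$.
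\end{theorem}

If $\phi$ satisfies (i), (ii) and is superstable, then, by Ruelle \cite{Ruelle}, tempered Gibbs measures exist for all $\beta,\zeta>0$ and each of them satisfies (iii). Theorem~\ref{thm:main} therefore covers all tempered Gibbs measures of
\begin{itemize}
\item the Lennard-Jones potential $|q|^{-12}-|q|^{-6}$ in $d\le5$,
\item the potentials $|q|^{-\nu}$ with $\nu>d$ and $\nu\ge2$,
\item the Yukawa potential $e^{-|q|}/|q|$,
\item every superstable $\phi\in C^2(\R^d)$ of finite range.
\end{itemize}
Elastic hard spheres and non-integrable tails, such as that of the Coulomb potential, are not covered.

The proof is based on the strategy of Griesemer and Ku{\ss}maul \cite{GK}, who put the method of Wienholtz and Simader \cite{Wien,Sim} into abstract form. To show that a vector $u$ in the kernel of the adjoint vanishes, they apply cutoffs $\chi_n$ for which $\chi_nu$ lies in a form domain. They then bound $\chi_nu$ by a commutator term, which has to be small only along a subsequence. Our operator is not semi-bounded, and we use cutoffs of a different kind. For $p=2$ they are defined as follows. Let
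\[
 \EE_n(f)=\frac14\int|\nabla f|_n^4\,d\mu,
\]
where $|\cdot|_n$ is a weighted $\ell^2$-norm over the particles, with weights that decrease geometrically in $n$. For $u\in\ker(L^*\pm1)$ let $\chi_nu$ maximize $\sprod{u}{f}-\EE_n(f)$ subject to $|f|\le1$. Then $\chi_nu$ belongs to the domain of the closure of $L$, and we show that
\begin{equation}\label{sketch}
 \sprod{u}{\chi_nu}=|\sprod{u}{L\chi_nu}|\le Cn\,\EE_n(\chi_nu)+o(1).
\end{equation}
The left-hand side tends to $\|u\|_1$. The energies $\EE_n(\chi_nu)$ are summable while $1/n$ is not, so the right-hand side tends to zero along a subsequence. Hence $u=0$. To prove \eqref{sketch} we compare $L$ with truncated operators. Configurations with close encounters or dense clusters are removed by a localization estimate of IMS type.

This argument uses only static properties of $\mu$. It needs neither decay of correlations nor any information on solutions of Newton's equations. The equilibrium dynamics is obtained as a by-product.

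That dynamics was first constructed, for various classes of potentials, in \cite{Sinai,Lanford,MPP75,PPT}; see also \cite{Spohn}. Such a construction gives one self-adjoint extension of $iL$, but it does not exclude others. From this literature we take the use of logarithmic bounds on local fluctuations and of partial dynamics that preserve $\mu$; for smooth versions of the latter compare \cite{FLO}. The summability argument is that of \cite[Section 4]{GK}, where it is attributed to Falconi \cite{Falconi}. Our commutator bound is related to Nelson's commutator theorem \cite{FL} and to the theory of transport equations of DiPerna and Lions \cite{DL,AT}. In that theory, test functions given by a variational problem were used by Seis \cite{Seis}.

Section~\ref{sec:abstract} contains the abstract criterion, and Section~\ref{sec:gas} the proof of Theorem~\ref{thm:main}. Consequences for the time evolution are drawn in Section~\ref{sec:dynamics}. The appendix collects auxiliary facts on Gibbs measures and two counterexamples.

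\section{The abstract criterion}\label{sec:abstract}

Let $(\Omega,\mu)$ be a probability space. Fix $1<p<\infty$ and put $p'=p/(p-1)$ and $r=2p$. From now on all functions are real, and $\sprod{u}{f}=\int uf\,d\mu$. Let $\DD\subset L^\infty(\mu)$ be dense in $L^2(\mu)$, and suppose that $g(f_1,\dots,f_N)\in\DD$ whenever $g$ is smooth and $f_1,\dots,f_N\in\DD$.

Let $\nabla$ be a linear map from $\DD$ into the $L^r$-sections of a measurable field of separable Hilbert spaces over $\Omega$, with fiber norm $|\cdot|_1$. We assume that $\nabla$ obeys the chain rule and is closable in $L^r(\mu)$. The domain $Q$ of its closure is a reflexive Banach space. By approximation, the chain rule extends to $f_1,\dots,f_N\in Q$ and $g\in C^1$ with bounded gradient. In particular, the bounded elements of $Q$ form an algebra. A \emph{vector field} $V$ is a measurable section of the dual field, and the pairing is written $V\cdot\xi$. Our first two hypotheses are:

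\begin{itemize}
\item[(a)] The fibers carry measurable Hilbert norms $|\cdot|_n$, $n\in\N$, such that $|\xi|_{n+1}\le\frac12|\xi|_n$ and $|\xi|_n\ge c_n|\xi|_1$ with constants $c_n>0$. The dual norms are denoted by $|\cdot|_n^*$.
\item[(b)] $Lf=b\cdot\nabla f$ for $f\in\DD$, where $b$ is a vector field with $|b|_1^*\in L^r(\mu)$.
\end{itemize}
For $f\in Q$ let
\[
 \EE_n(f)=\frac1r\int|\nabla f|_n^r\,d\mu .
\]
Let $0\le K\in L^\infty(\mu)$. We call a vector field $V$ \emph{$n$-admissible with rate $K$} if, for small $|s|$, there are measurable maps $T_s:\Omega\to\Omega$ with $\mu\circ T_s^{-1}\ll\mu$ such that every $f\in Q$ satisfies $f\circ T_s\in Q$ and
\begin{gather}
 s^{-1}(f\circ T_s-f)\to V\cdot\nabla f\quad\text{in }L^r(\mu)\qquad(s\to0),\label{adm1}\\
 \limsup_{s\to0}\,|s|^{-1}\big(\EE_n(f\circ T_s)-\EE_n(f)\big)\le\int K|\nabla f|_n^r\,d\mu.\label{adm2}
\end{gather}
We assume that, for large $n$, there are $n$-admissible vector fields $V_n$ with rates $K_n$ such that the following holds:
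\begin{itemize}
\item[(c)] $\sup_n\big\||b-V_n|_n^*\big\|_r<\infty$.
\item[(d)] $K_n\le h_n+\psi_n^r$, with numbers $h_n>0$ and bounded functions $0\le\psi_n\in Q$ satisfying
\[
 \sum_n\frac1{h_n}=\infty,\qquad \|\psi_n\|_{rp}+\big\||\nabla\psi_n|_n\big\|_r\to0\quad(n\to\infty).
\]
\end{itemize}

\begin{theorem}\label{thm:abstract}
Under Hypotheses $\mathrm{(a)-(d)}$, both $(1+L)\DD$ and $(1-L)\DD$ are dense in $L^p(\mu)$.
\end{theorem}

For $u\in L^{p'}(\mu)$ we let $\chi_nu$ be a maximizer in
\begin{equation}\label{def-cutoff}
 I_n=\sup\big\{\sprod{u}{f}-\EE_n(f)\ \big|\ f\in Q,\ |f|\le1\big\}.
\end{equation}

\noindent\emph{Remarks.}
\begin{enumerate}
\item If $p=2$ and $L$ is skew-symmetric, the conclusion means that $iL$ is essentially self-adjoint on the complex span of $\DD$.
\item With $r=2$, and with the constraint in \eqref{def-cutoff} replaced by a penalty $\frac12\|f\|_2^2$, we would have $\chi_n=(1+N_n)^{-1}$, where $N_n$ is the operator of the form $2\EE_n$. Then \eqref{adm2} would play the role of a bound on the commutator of $N_n$ with $V\cdot\nabla$. The constraint $|f|\le1$ makes the estimate \eqref{IMS}, below, linear in $u$. This is what allows $K_n$ to be large on sets of small measure.
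\end{enumerate}

\begin{proof}
Let $u\in L^{p'}(\mu)$ annihilate one of the two ranges, and put $f_n=\chi_nu$ and $e_n=r\EE_n(f_n)$. By (b) and H\"older's inequality, $f\mapsto b\cdot\nabla f$ is continuous from $Q$ to $L^p(\mu)$. Hence $\sprod{u}{f_n}=\pm\sprod{u}{b\cdot\nabla f_n}$. We write $b=V_n+(b-V_n)$ and use (c), (d) and Lemma~\ref{lem:variation}, below. This gives
\begin{align*}
 \sprod{u}{f_n}&\le\int K_n|\nabla f_n|_n^r\,d\mu+C\|u\|_{p'}\,e_n^{1/r}\\
 &\le h_ne_n+\Big(\|u\|_{p'}^{1/r}\|\psi_n\|_{rp}+r\big\||\nabla\psi_n|_n\big\|_r\Big)^r+C\|u\|_{p'}\,e_n^{1/r}.
\end{align*}
By Lemma~\ref{lem:cutoff}, the left-hand side tends to $\|u\|_1$ and $\sum_ne_n<\infty$. The last two terms on the right thus tend to zero. Moreover, $\liminf_nh_ne_n=0$ because $\sum_n1/h_n=\infty$. We conclude that $u=0$.
\end{proof}

\begin{lemma}\label{lem:cutoff}
Assume $\mathrm{(a)}$ and let $u\in L^{p'}(\mu)$. Then the supremum in \eqref{def-cutoff} is attained, and
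\[
 \lim_{n\to\infty}\sprod{u}{\chi_nu}=\|u\|_1,\qquad\sum_n\EE_n(\chi_nu)\le2\|u\|_1 .
\]
\end{lemma}

\begin{proof}
The functional in \eqref{def-cutoff} is concave and continuous on a closed convex subset of $Q$, and maximizing sequences are bounded in $Q$. So a maximizer exists. We have $0\le I_n\le\sprod{u}{\chi_nu}\le\|u\|_1$. The supremum of $\sprod{u}{f}$ over all $f\in\DD$ with $|f|\le1$ is $\|u\|_1$, and $\EE_n(f)\to0$ for each such $f$. Hence $I_n\to\|u\|_1$, which proves the first assertion. Using $\chi_nu$ as a trial function for $I_{n+1}$, we find
\[
 I_{n+1}\ge\sprod{u}{\chi_nu}-\tfrac12\EE_n(\chi_nu)=I_n+\tfrac12\EE_n(\chi_nu).
\]
Summation over $n$ gives the second assertion.
\end{proof}

\begin{lemma}\label{lem:variation}
Assume $\mathrm{(a)}$, let $u\in L^{p'}(\mu)$ and $f=\chi_nu$. If $V$ is $n$-admissible with rate $K$, then
\begin{equation}\label{comm}
 |\sprod{u}{V\cdot\nabla f}|\le\int K|\nabla f|_n^r\,d\mu .
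\end{equation}
If $0\le\psi\in Q$ is bounded, then
\begin{equation}\label{IMS}
 \big\|\psi|\nabla f|_n\big\|_r\le\sprod{|u|}{\psi^r}^{1/r}+r\big\||\nabla\psi|_n\big\|_r .
\end{equation}
\end{lemma}

\begin{proof}
Since $f\circ T_s$ is a trial function in \eqref{def-cutoff},
\[
 \sprod{u}{f\circ T_s-f}\le\EE_n(f\circ T_s)-\EE_n(f).
\]
We divide by $|s|$ and let $s\to0$ from either side. By \eqref{adm1} and \eqref{adm2} this proves \eqref{comm}.

For small $s>0$, $(1-s\psi^r)f$ is a trial function as well. Differentiating at $s=0$ and using $|f|\le1$, we obtain
\[
 \int\psi^r|\nabla f|_n^r\,d\mu\le\sprod{|u|}{\psi^r}+r\int\psi^{r-1}|\nabla f|_n^{r-1}|\nabla\psi|_n\,d\mu .
\]
By H\"older's inequality, the three terms $x,y,w$ in \eqref{IMS} satisfy $x^r\le y^r+wx^{r-1}$. This implies $x\le y+w$.
\end{proof}

\section{Essential self-adjointness of the Liouville operator}\label{sec:gas}

We now assume (i)--(iii) and verify the hypotheses of Theorem~\ref{thm:abstract}. We choose the unit of length so that $\rho\le1/2$. The letters $C,c$ denote positive constants that depend only on $d,\phi,\mu$ and $p$, unless stated otherwise. Let
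\[
 k(q)=\jb{q}^{-a}e^{-\kappa\jb{q}},\qquad m(q)=\big(1+(|q|-\rho)^{-\alpha}\big)k(q),
\]
and abbreviate $k_i=k(q_i)$ and $m_{ij}=m(q_i-q_j)$. We have $|\nabla k|\le Ck$. From $\jb{x+y}\le\jb{x}+\jb{y}$ we get
\begin{equation}\label{conv}
 k(x)k(y)\le Ck(x+y)\big(\jb{x}^{-a}+\jb{y}^{-a}\big),
\end{equation}
an inequality familiar from Lieb-Robinson bounds \cite{NOS}. Let $\Omega$ be the set of configurations with $|q_i-q_j|>\rho$ for $i\ne j$ and with $\sum_ik_i<\infty$. It has full measure. We define
\[
 A_i=1+|v_i|^2+\sum_{j\ne i}m_{ij},\qquad A(S)=\max\big(\{1\}\cup\{A_i\mid|q_i|\le S\}\big).
\]
Then $|F_i|\le CA_i$, and
\begin{equation}\label{cube}
 \text{a unit cube that contains $q_i$ contains at most $CA_i$ particles.}
\end{equation}
Put $\gamma=\min(1,\nu/\alpha)$ if $\alpha>0$, and $\gamma=1$ if $\alpha=0$. By Lemma~\ref{lem:moments} and \eqref{cube},
\begin{equation}\label{tail}
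 \mu\big(A(S)>\lambda\big)\le CS^de^{-c\lambda^\gamma}\quad(S,\lambda\ge1),\qquad\sup_\Delta\Big\|\sum_{q_i\in\Delta}A_i^2\Big\|_t<\infty\quad(t<\infty),
\end{equation}
where $\Delta$ runs over all unit cubes.

For $f\in\DD$ let $\nabla f=(\nabla_{q_i}f,\nabla_{v_i}f)_i$. The fiber over $\omega$ consists of families $\xi=(x_i,y_i)_i$ indexed by the particles. For these, and for vector fields $V=(V_i^q,V_i^v)_i$, we set
\begin{align*}
 |\xi|_n^2&=4^{-n}\sum_ik_i^{-1}\big(n^{-2}|x_i|^2+|y_i|^2\big),\\
 (|V|_n^*)^2&=4^n\sum_ik_i\big(n^2|V_i^q|^2+|V_i^v|^2\big).
\end{align*}
Then (a) holds. By \eqref{tail}, (b) holds with $b=(v_i,F_i)_i$. By Lemma~\ref{lem:ibp}, $\nabla$ is closable and $L$ is skew-symmetric. The divergence of a vector field with respect to $\mu$ is
\begin{equation}\label{def-div}
 \dv V=\sum_i\big(\nabla_{q_i}\cdot V_i^q+\nabla_{v_i}\cdot V_i^v+\beta F_i\cdot V_i^q-\beta v_i\cdot V_i^v\big).
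\end{equation}
We write $D_V\xi$ for the gradient of $V\cdot\xi$ with $\xi$ held fixed.

The truncation radius $R=R_n$ is defined by
\begin{equation}\label{def-R}
 R^{d-a}e^{-\kappa R}=4^{-n}n^{-2}.
\end{equation}
We take $n$ so large that $R\ge1$. Then $\log R\le Cn$, and $R\le Cn$ if $\kappa>0$. Since (ii) gives $\gamma\ge1/2$ if $\kappa=0$, we have in all cases
\begin{equation}\label{R-bounds}
 \log(nR)\le Cn^{2\gamma},\qquad 4^{-n}k(q)^{-1}\le Cn^2R^d\quad(|q|\le R+4).
\end{equation}
Fix a smooth non-decreasing function $\sigma$ with $\sigma=0$ on $(-\infty,1]$ and $\sigma=1$ on $[2,\infty)$. For $S\ge1$ let $\theta_S(q)=1-\sigma(|q|-S+1)$. This function equals $1$ for $|q|\le S$ and $0$ for $|q|\ge S+1$. With $\theta_i=\theta_R(q_i)$ we define the vector field
\[
 W_i=\big(\theta_iv_i,\ \theta_iF_i+\beta^{-1}\nabla\theta_R(q_i)\big).
\]
The next two lemmas describe $W$ and the functions that cut off unfavorable configurations.

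\begin{lemma}\label{lem:W}
Let $A=A(R+2)$. Then $\dv W=0$, $|W|_n^*\le Cn2^nA^{3/2}$, and
\[
 \max_i|W_i^q|\le n+A/n,\qquad|D_W\xi|_n\le C(n+A/n)\,|\xi|_n .
\]
\end{lemma}

\begin{proof}
The first claim follows by inserting $W$ into \eqref{def-div}, and the second from \eqref{cube}. The third follows from $\theta_i|v_i|\le A^{1/2}\le n+A/n$.

Write $D_W\xi=(x_i',y_i')_i$. Then $y_i'=\theta_ix_i$ and, by (i),
\[
 |x_i'|\le CA^{1/2}|x_i|+CA|y_i|+C\sum_{j\ne i}\theta_jm_{ij}|y_j| .
\]
In view of the factor $n^{-2}$ in $|\cdot|_n^2$, it remains to show that
\begin{equation}\label{schur}
 \sum_ik_i^{-1}\Big(\sum_{j\ne i}\theta_jm_{ij}|y_j|\Big)^2\le CA^2\sum_jk_j^{-1}|y_j|^2 .
\end{equation}
We claim that $\sum_{j\ne i}\theta_jm_{ij}k_j\le CAk_i$ for every $i$. Terms with $|q_i-q_j|\le1$ occur only if $|q_i|\le R+2$. For them $k_j\le Ck_i$, so they add up to at most $CA_ik_i\le CAk_i$. For the other terms, \eqref{conv} gives
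\[
 m_{ij}k_j\le Ck_i\big(\jb{q_i-q_j}^{-a}+\jb{q_j}^{-a}\big).
\]
By \eqref{cube}, each unit cube contains at most $CA$ particles with $\theta_j\ne0$. Since $a>d$, the claim follows. By the claim and the Cauchy-Schwarz inequality, the left-hand side of \eqref{schur} is at most
\[
 CA\sum_j\Big(\theta_j\sum_{i\ne j}m_{ij}\Big)k_j^{-1}|y_j|^2 .
\]
The expression in parentheses is at most $A$, which proves \eqref{schur}.
\end{proof}

\begin{lemma}\label{lem:psi}
For $1\le S\le R+3$ and $\lambda\ge1$ let
\[
 \psi_{S,\lambda}=\sigma(2B),\qquad B=\sum_i\theta_S(q_i)^2\,\sigma(A_i/\lambda).
\]
Then $\psi_{S,\lambda}$ belongs to the space $Q_\infty\subset Q$ of Lemma~\ref{lem:test}. It equals $1$ where $A(S)\ge2\lambda$ and $0$ where $A(S+1)\le\lambda$, and its gradient vanishes on both sets. Moreover,
\begin{align}
 |\nabla\psi_{S,\lambda}|_n&\le C(nR\lambda)^C,\label{psi1}\\
 \|\psi_{S,\lambda}\|_{2rp}+\big\||\nabla\psi_{S,\lambda}|_n\big\|_r&\le C(nR\lambda)^Ce^{-c\lambda^\gamma}.\label{psi2}
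\end{align}
\end{lemma}

\begin{proof}
The function $B$ does not change if $m$ is replaced by a function in $C^1(\R^d)$ that agrees with $m$ where $m\le2\lambda$ and is at least $2\lambda$ elsewhere. So $B$ and $\psi_{S,\lambda}$ belong to $Q_\infty$ by Lemma~\ref{lem:test}. On the two sets in the statement we have $B\ge1$ and $B=0$, respectively, which proves the assertions about them.

For \eqref{psi1} we may assume $B<1$. By \eqref{R-bounds}, the part of $\nabla B$ in which the derivative falls on $\theta_S^2$ has squared norm at most $Cn^2R^dB$. The remaining part involves only indices $i$ with $|q_i|\le R+4$ and $A_i\le2\lambda$. By \eqref{cube} there are at most $C\lambda R^d$ of them. For such $i$ and all $j\ne i$ we have $m_{ij}\le2\lambda$, and hence $|\nabla m(q_i-q_j)|\le C\lambda^Ck(q_i-q_j)$. Thus $|\nabla_{z_i}A_i|\le C\lambda^C$. Since $k(q_i-q_j)k_i\le Ck_j$ by \eqref{conv}, we also have
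\[
 \sum_{j\ne i}k_j^{-1}|\nabla_{z_j}A_i|^2\le C\lambda^Ck_i^{-1}\sum_{j\ne i}k(q_i-q_j)\le C\lambda^{C}k_i^{-1}.
\]
Together with \eqref{R-bounds} this proves \eqref{psi1}. Estimate \eqref{psi2} follows from \eqref{psi1} and \eqref{tail}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
It suffices to treat $1<p<\infty$. We apply Theorem~\ref{thm:abstract} with
\[
 V_n=V=(1-\psi)W,\qquad\psi=\psi_{R+2,M},\qquad M=n^{3/\gamma}.
\]
By Lemma~\ref{lem:psi}, $V$ and its derivatives vanish unless $A(R+2)<2M$. We have
\begin{equation}\label{DV}
 D_V\xi=(1-\psi)D_W\xi-(W\cdot\xi)\nabla\psi,\qquad\dv V=-W\cdot\nabla\psi .
\end{equation}

\medskip\noindent
\underline{\emph{Step 1}}. $V$ is $n$-admissible with the bounded rate
\begin{equation}\label{rate}
 K_n=C(1-\psi)\big(n+A(R+2)/n\big)+C|W|_n^*\,|\nabla\psi|_n .
\end{equation}

In this step $n$ is fixed, and $C_n$ denotes constants that may depend on it. Let $T_s$ move each particle $z_i$ to $z_i+sV_i(\omega)$.

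We first determine how $T_s$ acts on $\mu$. Let $\Lambda=\{|q|<R+2\}$. Condition on the configuration outside $\Lambda$ and on the number $N$ of particles in $\Lambda$. These particles then have a density proportional to $e^{-\beta H}$ on the convex set $(\Lambda\times\R^d)^N$. Here $H$ is their kinetic energy plus the potential energy of all pairs with at least one particle in $\Lambda$. On this set $V$ is a vector field of class $C^1$; if $\alpha>0$, it is extended by zero to the points where some distance is at most $\rho$. By \eqref{cube} it vanishes identically if $N>C_n$. It is bounded by $C_n$, as are its first derivatives, and $V_i=0$ for $|q_i|\ge R+1$. Hence $T_s$ is a diffeomorphism of $(\Lambda\times\R^d)^N$ for small $|s|$, uniformly in the conditioning.

If $V(\omega)\ne0$ and $\alpha>0$, then the gaps $|q_i-q_j|-\rho$ with $q_i\in\Lambda$ are at least $1/C_n$. So for small $|s|$, and also if $\alpha=0$, the moving particles satisfy $A_i\le CM$ on the whole segment from $\omega$ to $T_s\omega$. It follows that $|H\circ T_s-H|\le C_n|s|$. A change of variables now gives
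\begin{equation}\label{change}
 \int J_s\,(g\circ T_s)\,d\mu=\int g\,d\mu,\qquad J_s=\det(DT_s)\,e^{-\beta(H\circ T_s-H)},
\end{equation}
where $|J_s-1|\le C_n|s|$ and $\partial_sJ_s|_{s=0}=\dv V$. The maps $g\mapsto J_s\,(g\circ T_s)$ are isometries of $L^1(\mu)$. As $s\to0$ they converge to the identity on $\DD$, and hence strongly.

Next we show that $f\circ T_s\in Q$ for $f\in\DD$. In the definition of $V$ we may replace $\nabla\phi$ by a $C^1$-function on $\R^d$ that vanishes at the origin and agrees with $\nabla\phi$ where $m\le3M$. Lemma~\ref{lem:test} with $g=\psi$ then shows that $\sum_i\varphi(z_i+sV_i)\in Q$ for $\varphi\in C_0^\infty(\R^{2d})$. Hence $f\circ T_s\in Q$, and
\[
 \nabla(f\circ T_s)=(1+sD_V)\big((\nabla f)\circ T_s\big).
\]
Moving $q_i$ changes $k_i$ by a factor of at most $\exp(C|s||V_i^q|)$. So, by \eqref{DV} and Lemma~\ref{lem:W},
\begin{equation}\label{pullback}
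 |\nabla(f\circ T_s)|_n\le e^{|s|K'}\,\big(|\nabla f|_n\circ T_s\big),
\end{equation}
where $K'$ has the form \eqref{rate}. It is bounded by Lemmas~\ref{lem:W} and~\ref{lem:psi}. By \eqref{change} and \eqref{pullback}, composition with $T_s$ is bounded on $Q$, and \eqref{pullback} extends to all $f\in Q$.

For $f\in\DD$ we have $f\circ T_s-f=\int_0^sV\cdot((\nabla f)\circ T_{s'})\,ds'$. This gives \eqref{adm1} for $f\in\DD$, as well as $\|f\circ T_s-f\|_r\le C_n|s|\,\big\||\nabla f|_n\big\|_r$. By density, \eqref{adm1} holds on $Q$.

Finally, let $f\in Q$ and $G_s=J_s\,(|\nabla f|_n^r\circ T_s)$. By \eqref{change} and \eqref{pullback},
\[
 \frac{\EE_n(f\circ T_s)-\EE_n(f)}{|s|}\le\frac1r\int\frac{e^{r|s|K'}J_s^{-1}-1}{|s|}\,G_s\,d\mu .
\]
Here $G_s\to|\nabla f|_n^r$ in $L^1(\mu)$. The quotient under the integral is uniformly bounded and tends to $rK'\mp\dv V$ as $s\to0^\pm$. So \eqref{adm2} holds with $K'+|\dv V|$. By \eqref{DV}, this is bounded by an expression of the form \eqref{rate}.

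\medskip\noindent
\underline{\emph{Step 2}}. Hypothesis (c) is satisfied.

We have $b-V=(b-W)+\psi W$ and
\[
 (|b-W|_n^*)^2\le C4^nn^2\sum_{|q_i|\ge R}k_iA_i^2 .
\]
We split the sum into unit cubes and use \eqref{tail}. The $L^{r/2}$-norm of the right-hand side is then at most $C4^nn^2R^{d-a}e^{-\kappa R}$, which equals $C$ by \eqref{def-R}. In the same way, $\big\||W|_n^*\big\|_{2r}\le Cn2^n$. By \eqref{psi2} and $\log R\le Cn$, we have $\|\psi\|_{2r}\le e^{Cn-cn^3}$. Hence $\big\|\psi|W|_n^*\big\|_r\to0$.

\medskip\noindent
\underline{\emph{Step 3}}. Hypothesis (d) is satisfied.

Let $\Gamma\ge1$ be a constant, to be fixed below. The first term in \eqref{rate} is at most $C\Gamma n$ where $A(R+2)<2\Gamma n^2$, and at most $CM$ everywhere. The second term vanishes unless $A(R+2)<2M$ and $A(R+3)>M$. By Lemma~\ref{lem:W} and \eqref{psi1} it is at most $e^{Cn}$. Therefore $K_n\le h_n+\psi_n^r$ with
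\[
 h_n=C\Gamma n,\qquad\psi_n=CM\,\psi_{R+2,\,\Gamma n^2}+e^{Cn}\,\psi_{R+3,\,M/2}.
\]
Clearly $\sum_n1/h_n=\infty$. By \eqref{psi2} and \eqref{R-bounds},
\[
 \|\psi_n\|_{rp}+\big\||\nabla\psi_n|_n\big\|_r\le C\Gamma^C\exp\big((C-c\Gamma^\gamma)n^{2\gamma}\big)+e^{Cn-cn^3},
\]
with $C$ and $c$ independent of $\Gamma$. For large $\Gamma$ this tends to zero as $n\to\infty$.

\medskip
Theorem~\ref{thm:abstract} now shows that $(1\pm L)\DD$ is dense in $L^p(\mu)$. Since $L$ is skew-symmetric, the case $p=2$ gives the essential self-adjointness of $iL$.
\end{proof}

\section{Uniqueness of the time evolution}\label{sec:dynamics}

Theorem~\ref{thm:main} determines the dynamics of observables, of states and of individual configurations.

\begin{corollary}\label{cor:dynamics}
Assume $\mathrm{(i)-(iii)}$.
\begin{enumerate}
\item There is a measure preserving flow $\Phi_t$ on $(\Omega,\mu)$ whose generator in $L^p(\mu)$ is the closure of $(L,\DD)$, for every $1\le p<\infty$.
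\item Let $1<p<\infty$, and let $(u_t)_{0\le t\le T}$ be a bounded measurable family in $L^{p'}(\mu)$ with
\[
 \sprod{u_t}{f}=\sprod{u_0}{f}+\int_0^t\sprod{u_s}{Lf}\,ds\qquad(f\in\DD,\ 0\le t\le T).
\]
Then $u_t=u_0\circ\Phi_{-t}$.
\item Let $(\omega_t)_{0\le t\le T}$ be a measurable stochastic process in $\Omega$ such that the law of each $\omega_t$ is bounded by a fixed multiple of $\mu$. If
\[
 f(\omega_t)=f(\omega_0)+\int_0^t(Lf)(\omega_s)\,ds\quad\text{a.s.}\qquad(f\in\DD,\ 0\le t\le T),
\]
then $\omega_t=\Phi_t(\omega_0)$ almost surely, for each $t$.
\end{enumerate}
\end{corollary}

\noindent\emph{Remark.} No sign condition is imposed in Part 2. In particular, a function $u\in L^2(\mu)$ is a constant of the motion if and only if it is orthogonal to $L\DD$.

\begin{proof}
Let $\bar L$ be the closure of $L$ in $L^2(\mu)$ and $U_t=e^{t\bar L}$. For $g\in C_b^\infty(\R)$, the chain rule $Lg(f)=g'(f)Lf$ extends from $\DD$ to $f\in D(\bar L)$. Thus $g(U_tf)$ and $U_tg(f)$ solve the same Cauchy problem, and they coincide. By continuity this holds for all $f\in L^2(\mu)$. Choosing $g$ with zero set $\{0,1\}$, we see that $U_t$ maps indicator functions to indicator functions. So $U_t$ is a continuous group of automorphisms of the measure algebra. On a standard probability space, such a group is induced by a measurable flow \cite{Mackey}. The flow acts as a strongly continuous group of isometries on $L^p(\mu)$, and its generator extends $L$. Since $(1-L)\DD$ is dense, $\DD$ is a core. This proves Part 1.

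For Part 2 let $P_tf=\sprod{u_t}{f}$. For Part 3 let $p=2$ and $P_tf=f(\omega_t)$, regarded as a square integrable random variable. In both cases the maps $P_t$ are uniformly bounded on $L^p(\mu)$ and $P_tf=P_0f+\int_0^tP_sLf\,ds$ on $\DD$. Hence they are strongly continuous in $t$, and by Part 1 the identity extends to the domain of the generator. It follows that $s\mapsto P_sU_{t-s}f$ has derivative zero for $f\in\DD$. So $P_tf=P_0U_tf$, which proves both parts.
\end{proof}

\appendix
\section{Appendix}

In the three lemmas below we assume (i)--(iii) and use the notation of Section~\ref{sec:gas}. The expectation with respect to $\mu$ is denoted by $\E$. A Gibbs measure satisfies the Georgii-Nguyen-Zessin identity \cite{NZ}
\begin{equation}\label{GNZ}
 \E\sum_iG(z_i,\omega\setminus z_i)=\zeta\int_{\R^{2d}}\E\big[G(z,\omega)\,w(z,\omega)\big]\,dz\qquad(G\ge0),
\end{equation}
where $w(z,\omega)=\exp\big(-\beta|v|^2/2-\beta\sum_j\phi(q-q_j)\big)$ for $z=(q,v)$. Expanding the product and using the Ruelle bound, we also have
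\begin{equation}\label{product}
 \E\prod_j\big(1+g(q_j)\big)\le\exp\Big(C_0\int g\,dq\Big)\qquad(g\ge0).
\end{equation}
In particular, $\sum_jk_j$ has moments of all orders.

\begin{lemma}\label{lem:moments}
There is $\delta>0$ such that $\E\sum_{q_i\in\Delta}\exp(\delta A_i^\gamma)\le C|\Delta|$ for all Borel sets $\Delta\subset\R^d$.
\end{lemma}

\begin{proof}
Let $\tilde m=\min(m,m^\gamma)$. By subadditivity of $x\mapsto x^\gamma$,
\[
 A_i^\gamma\le1+|v_i|^2+\sum_{j\ne i}\tilde m(q_i-q_j).
\]
If $\alpha>0$, then $\tilde m(q)\le C(|q|-\rho)^{-\nu}\le C\phi(q)$ for small $|q|-\rho>0$. So for small $\delta<\beta/2$ the function $g=(e^{\delta\tilde m-\beta\phi}-1)_+$, set to zero on $\{|q|\le\rho\}$, is bounded. By (i) it is integrable. The assertion follows from \eqref{GNZ} and from \eqref{product} applied to the translates of $g$.
\end{proof}

The next lemma is standard, cf.\ \cite{AKR}.

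\begin{lemma}\label{lem:ibp}
The operator $L$ is skew-symmetric on $\DD$, and $\nabla$ is closable in $L^t(\mu)$ for $1<t<\infty$.
\end{lemma}

\begin{proof}
By (i) and (ii), $w(\cdot,\omega)$ is of class $C^1$ on $\R^{2d}$. It is annihilated by the Hamiltonian vector field $v\cdot\nabla_q-\sum_j\nabla\phi(q-q_j)\cdot\nabla_v$. For $f\in\DD$, the function $z\mapsto f(\omega\cup z)-f(\omega)$ has compact support. So \eqref{GNZ} and an integration by parts in $z$ give $\E[Lf]=0$. Applied to products, this shows that $L$ is skew-symmetric.

Let $V_i=e(z_i)$ with $e\in C_0^\infty(\R^{2d};\R^{2d})$. In the same way,
\[
 \E[g\,V\cdot\nabla f]=-\E\big[f\,(V\cdot\nabla g+g\dv V)\big]\qquad(f,g\in\DD),
\]
and $\dv V$ has moments of all orders by \eqref{tail}. If $f_\ell\to0$ and $\nabla f_\ell\to\xi$ in $L^t$, it follows that $V\cdot\xi=0$ almost surely. Letting $e$ run through a suitable countable set, we get $\xi=0$.
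\end{proof}

Let $Q_\infty$ be the set of functions $f$ for which there are $f_\ell\in\DD$ such that $f_\ell\to f$ and $\nabla f_\ell$ converges, both in $L^t$ for every $t<\infty$.

\begin{lemma}\label{lem:test}
Let $g\in Q_\infty$, and let $U\in C^1(\R^d;\R^N)$ with $|U|+|\nabla U|\le Ck$. Suppose that $\Psi\in C^1(\R^{2d}\times\R^N\times\R)$ vanishes for $|q|\ge S$, and that $\Psi$ and $\nabla\Psi$ are polynomially bounded. Then
\[
 f=\sum_i\Psi\Big(z_i,\ \sum_jU(q_i-q_j),\ g\Big)
\]
belongs to $Q_\infty$, and $\nabla f$ is obtained by termwise differentiation.
\end{lemma}

\begin{proof}
Let $g_\ell\in\DD$ approximate $g$. Let $\eta_\ell(z)=\eta(z/\ell)$, where $\eta\in C_0^\infty(\R^{2d})$ equals $1$ near the origin, and put
\[
 f_\ell=\sum_i\eta_\ell(z_i)\,\Psi\Big(z_i,\ \sum_j\eta_\ell(z_j)U(q_i-q_j),\ g_\ell\Big).
\]
For $|q_i|\le S$, the $j$th term of the inner sum and its derivatives are bounded by a constant times $k_j$, uniformly in $\ell$. Since $\sum_jk_j^{-1}k_j^2<\infty$, the functions $f_\ell$ and $\nabla f_\ell$ converge in measure to $f$ and to its termwise gradient. Moreover, $|f_\ell|+|\nabla f_\ell|_1$ is bounded by a fixed polynomial in $\sum_{|q_i|\le S}(1+|v_i|)$, $\sum_jk_j$, $|g_\ell|$ and $|\nabla g_\ell|_1$. So the convergence holds in every $L^t$, and it suffices to show that $F=f_\ell$ belongs to $Q_\infty$.

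The function $F$ depends only on the particles in a compact set $Y\subset\R^{2d}$, and it is a $C^1$-function of every finite tuple of particles. By inclusion and exclusion,
\[
 F(\omega)=\sum_{j\ge0}\ \sum_{i_1<\dots<i_j}G_j(z_{i_1},\dots,z_{i_j}),
\]
with symmetric $C^1$-functions $G_j$ supported in $Y^j$. Choose $0\le\varphi\in C_0^\infty(\R^{2d})$ with $\varphi=1$ on a neighborhood $Y'$ of $Y$, and let $\tau_J=1-\sigma\big(J^{-1}\sum_i\varphi(z_i)\big)$. As $J\to\infty$, $\tau_JF\to F$ and $\nabla(\tau_JF)\to\nabla F$ in every $L^t$.

On the support of $\tau_J$ at most $2J$ particles lie in $Y'$. We approximate $G_1,\dots,G_{2J}$ in the $C^1$-norm by symmetric finite sums of tensor products of functions in $C_0^\infty(Y')$. The sum of such a product over distinct indices is a polynomial in sums $\sum_i\varphi'(z_i)$ with $\varphi'\in C_0^\infty(Y')$, and these sums are bounded on the support of $\tau_J$. We thus obtain elements of $\DD$ that converge uniformly to $\tau_JF$, together with their gradients.
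\end{proof}

\subsection*{Counterexamples}

Theorem~\ref{thm:abstract} needs both (c) and (d). Let $\Omega=(0,1)\cup(1,2)$ with normalized Lebesgue measure, $\DD=\R+C_0^\infty(\Omega)$, $\nabla=L=d/dx$ and $|\xi|_n=2^{-n}|\xi|$. Then (a) and (b) hold and $L$ is skew-symmetric. However, the function equal to $e^x$ on $(0,1)$ and to $-e^{x-1}$ on $(1,2)$ annihilates $(1+L)\DD$.
\begin{itemize}
\item[(1)] The vector fields $V_n=0$ are admissible and satisfy (d).
\item[(2)] Let $V_n\in C_0^\infty(\Omega;[0,1])$ equal $1$ outside a set of measure $2^{-rn}$. These vector fields are admissible and satisfy (c).
\end{itemize}

\end{document}
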